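\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\oR}{{\mathbb R}}
\newcommand{\oZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Carriers of kernels and Nazarov's uncertainty principle]
{Carriers of kernels and Nazarov's uncertainty principle in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S,\Sigma\subset\oR^d$ have finite measure. We study the best
constant with which the $L^2$ norm of a function is controlled by its
norm outside $S$ and the norm of its Fourier transform outside
$\Sigma$. Jaming conjectured that this constant is at most
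$C\exp\{C(|S||\Sigma|)^{1/d}\}$, and proved the bound
$C\exp\{C|S||\Sigma|\}$ for arbitrary sets. We obtain the bound
$5\exp\{C(|S||\Sigma|)^{1/2}\}$ for all $d\ge2$, with $C$ independent
of $d$. This settles the conjecture in the plane. For $d\ge3$ we reach
the exponent $1/d$ up to a factor that depends polylogarithmically on
the shape of one of the sets. The proofs regard a partial Fourier
transform as the kernel of a bilinear form and compare the carriers of
this form in its two arguments.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the best constant $\cC(S,\Sigma)$ in the
inequality
\begin{equation}
\int_{\oR^d}|f|^2\le \cC(S,\Sigma)\left(\int_{\oR^d\setminus S}|f|^2+
\int_{\oR^d\setminus\Sigma}|\hat f|^2\right),\qquad f\in L^2(\oR^d),
\label{main}
\end{equation}
where $S$ and $\Sigma$ are sets of finite Lebesgue measure.
Benedicks~\cite{B} showed that the two integrals on the right vanish
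together only for $f=0$, and Amrein and Berthier~\cite{AB} showed that
$\cC(S,\Sigma)$ is finite. Neither argument gives the size of the
constant. For $d=1$ it was found by Nazarov~\cite{N}, whose theorem
states that
\begin{equation}
\cC(S,\Sigma)\le C\exp\{C|S||\Sigma|\}
\label{naz}
\end{equation}
with an absolute constant $C$.

Jaming~\cite{J} extended Nazarov's random periodization to several
variables, using the multidimensional Tur\'an lemma of~\cite{FM}. His
result is
\begin{equation}
\cC(S,\Sigma)\le C_d\exp\left\{C_d\min\left(|S||\Sigma|,\,
|S|^{1/d}w(\Sigma),\,w(S)|\Sigma|^{1/d}\right)\right\},
\label{jam}
\end{equation}
where $w$ is the mean width. He conjectured that the true order of
growth is
\begin{equation}
\cC(S,\Sigma)\le C_d\exp\{C_d(|S||\Sigma|)^{1/d}\},
\label{conj}
\end{equation}
which is the order attained by Gaussians. The estimate~\eqref{jam}
confirms this when one of the sets is comparable to a ball. But the
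measure of a set gives no control over its mean width, so for arbitrary
sets only the first term of the minimum is available. We know of no
earlier improvement of that term in any dimension.

We prove~\eqref{conj} for $d=2$, with no assumption on the sets. In
fact we show that
\begin{equation}
\cC(S,\Sigma)\le5\exp\{C(|S||\Sigma|)^{1/2}\}\qquad\text{for all }d\ge2,
\label{root}
\end{equation}
where $C$ is absolute. For $d\ge3$ we also improve the other two terms
of~\eqref{jam}: the linear dependence on the ratio
$w(\Sigma)/|\Sigma|^{1/d}$ is replaced by a power of its logarithm.
Moreover, \eqref{conj} holds in every dimension if one of the sets is a
product of linear and planar sets, or a union of a bounded number of
convex bodies. We do not prove~\eqref{conj} for arbitrary sets when
$d\ge3$. In that case the correct exponent is only shown to lie between
$1/d$ and $1/2$. Nor do we look for the best numerical constants.

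The approach resembles Soloviev's treatment of kernels
in~\cite{S}. There a carrier of a multilinear form is found for each
argument separately, with the other arguments fixed, and the product of
these carriers is then shown to carry the kernel (Theorems~8, 10
and~11 of~\cite{S}). We consider the bilinear form whose
kernel is the Fourier transform of $f$ in a part of the variables. The
carriers in~\cite{S} are cones, and passing to their product requires
decomposition theorems for entire functions. Ours are measurable sets
that carry the kernel up to an error in $L^2$, so this passage is
elementary. The new point is that~\eqref{naz} converts a carrier in
either argument into a carrier in the other. Each conversion shrinks the
product carrier, and its cost is charged to a separate layer of $S$ and
$\Sigma$. The total cost is therefore governed by the sum $|S|+|\Sigma|$
instead of the product.

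Two antecedents should be named. Meshulam~\cite{M} combined
uncertainty inequalities for a subgroup and a quotient of a finite
abelian group by a similar slicing, in a setting where supports are
exact. The absorption of small terms over many scales in our
Lemma~\ref{thin} follows the idea used by Shubin, Vakilian and
Wolff~\cite{SVW} for thin sets.

Section~2 fixes the notation and collects elementary estimates. In
Sect.~3 we introduce the carriers of the kernel and establish the
relations between them. These are used in Sect.~4 to prove the
conjecture in the plane. In Sect.~5 we obtain~\eqref{root} with a
constant independent of the dimension. The results with the exponent
$1/d$ for $d\ge3$ are proved in Sect.~6. In Sect.~7 we derive a
decomposition theorem, a version of Hardy's theorem for distribution
functions, and an observability estimate for the Schr\"odinger equation.

Apart from standard facts of real analysis, for which see~\cite{LL}, we
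use only Nazarov's theorem~\eqref{naz} and, in Sect.~5, the sharp
Hausdorff-Young inequality. The book~\cite{HJ} gives a general account
of inequalities of the type~\eqref{main}.

\section{Definitions and preliminary estimates}

The Fourier transform is $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$.
We write $\|f\|$ for the $L^2$ norm, $\|f\|_E$ for the norm in $L^2(E)$,
and $E^c$ for the complement of $E$. For any two Borel sets,
$\cC(S,\Sigma)\in(0,\infty]$ denotes the least constant
in~\eqref{main}. It increases with $S$ and $\Sigma$ and is unaffected by
null sets, so nothing is lost by taking all sets to be Borel. The
substitutions $f\to\overline{\hat f}$ and $f\to f\circ T^{-1}$ give
\begin{equation}
\cC(S,\Sigma)=\cC(\Sigma,S)=\cC(TS,(T^{t})^{-1}\Sigma),\qquad T\in GL(d,\oR).
\label{inv}
\end{equation}

If $f(x)=e^{-\pi|x|^2}$ and $Q=[-R,R]^d$, then $\hat f=f$ and
$\|f\|^2_{Q^c}\le d\,e^{-2\pi R^2}\|f\|^2$. Hence
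\begin{equation}
\cC(Q,Q)\ge\frac1{2d}\exp\left\{\frac\pi2(|Q||Q|)^{1/d}\right\},
\label{low}
\end{equation}
and the exponent in~\eqref{conj} cannot be lowered.

Let $\rho(E,F)$ be the norm of the operator
$u\to 1_F\,\widehat{1_Eu}$ on $L^2(\oR^d)$. The next lemma is well known
(see~\cite{HJ}).

\begin{lemma}\label{small}
We have $\rho(E,F)^2\le|E||F|$, and every $u\in L^2(\oR^d)$ satisfies
\begin{align}
\|\hat u\|^2_F&\le2|E||F|\,\|u\|^2+2\|u\|^2_{E^c},\label{e1}\\
\|u\|^2_E&\le2|E||F|\,\|u\|^2+2\|\hat u\|^2_{F^c}.\label{e2}
\end{align}
If $\rho(E,F)\le1/2$, and in particular if $|E||F|\le1/4$, then
$\cC(E,F)\le4$.
\end{lemma}

\begin{proof}
The squared Hilbert-Schmidt norm of the operator is $|E||F|$. Writing
$u=1_Eu+1_{E^c}u$, we get
$$
\|\hat u\|_F^2\le2\rho(E,F)^2\|u\|^2+2\|u\|^2_{E^c}.
$$
This gives~\eqref{e1}, and~\eqref{e2} follows by applying~\eqref{e1} to
$\overline{\hat u}$ with $E$ and $F$ interchanged. When
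$\rho(E,F)\le1/2$, adding $\|\hat u\|^2_{F^c}$ to both sides yields
$\|u\|^2\le4\|u\|^2_{E^c}+2\|\hat u\|^2_{F^c}$.
\end{proof}

\begin{definition}
We denote by $L_d$ the least number in $[0,\infty]$ such that
$$
\cC(E,F)\le4\exp\{L_d|E||F|\}
$$
for all sets $E,F\subset\oR^d$ of finite measure.
\end{definition}

Using Lemma~\ref{small} for $|E||F|\le1/4$ and~\eqref{naz} for
$|E||F|>1/4$, we see that $L_1<\infty$. This is the form in which
Nazarov's theorem will be applied.

\begin{lemma}\label{layers}
Let $\varphi\ge0$ be an integrable Borel function on $\oR^n$. There are
numbers $s_k\ge0$ and sets $A_k\subset A_{k+1}$, $k\in\oZ$, such that
$\bigcup_kA_k=\oR^n$ and
$$
|A_k|\le2^{k+1},\qquad \varphi\le s_k\ \text{ on }A_k^c,\qquad
\sum_{k\in\oZ}2^ks_k\le2\int\varphi .
$$
\end{lemma}

\begin{proof}
Let $\varphi^*(t)=\inf\{s\ge0\colon|\{\varphi>s\}|\le t\}$ be the
decreasing rearrangement of $\varphi$, and put $s_k=\varphi^*(2^k)$.
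Then $|\{\varphi>s_k\}|\le2^k$. We take $A_k$ to be the union of
$\{\varphi>s_k\}$ and the ball of measure $2^k$ centred at the origin.
The last inequality holds because $2^{k-1}s_k$ does not exceed the
integral of $\varphi^*$ over $[2^{k-1},2^k]$.
\end{proof}

\section{Carriers of the kernel}

Let $\oR^d=\oR^{d_1}\times\oR^{d_2}$ with $d_1,d_2\ge1$. We denote the
variables by $(x,y)$ and the dual variables by $(\xi,\eta)$. The set $S$
is sliced along the second factor and $\Sigma$ along the first:
$$
S_x=\{y\colon(x,y)\in S\},\qquad
\Sigma^\eta=\{\xi\colon(\xi,\eta)\in\Sigma\}.
$$
Given $f\in L^2(\oR^d)$, we put
$$
\ve_1=\|f\|^2_{S^c},\qquad\ve_2=\|\hat f\|^2_{\Sigma^c},\qquad
\ve=\ve_1+\ve_2,
$$
and let $g(x,\eta)$ be the Fourier transform of $f(x,y)$ with respect to
$y$. For almost all $x$ and almost all $\eta$, respectively,
\begin{equation}
g(x,\cdot)=\widehat{f(x,\cdot)},\qquad
\widehat{g(\cdot,\eta)}=\hat f(\cdot,\eta).
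\label{rows}
\end{equation}

The function $g$ is the kernel of a bilinear form on
$L^2(\oR^{d_1})\times L^2(\oR^{d_2})$. For $A\subset\oR^{d_1}$ and
$B\subset\oR^{d_2}$ we define
$$
r(A)=\|g\|^2_{A^c\times\oR^{d_2}},\qquad
c(B)=\|g\|^2_{\oR^{d_1}\times B^c},\qquad
m(A,B)=\|g\|^2_{(A\times B)^c}.
$$
Thus $r(A)$ is the error with which $A$ carries the form in its first
argument, $c(B)$ is the error for $B$ in the second argument, and
$m(A,B)$ is the error with which $A\times B$ carries the kernel. The
counterpart of Theorem~8 of~\cite{S} is the evident inequality
\begin{equation}
\max\{r(A),c(B)\}\le m(A,B)\le r(A)+c(B).
\label{prod}
\end{equation}
The carriers in the two arguments are linked as follows.

\begin{lemma}\label{transfer}
If $\cC(S_x,B)\le Q$ for all $x\notin A$, then
$$
r(A)\le Q\,(c(B)+\ve_1).
$$
If $\cC(A,\Sigma^\eta)\le Q$ for all $\eta\notin B$, then
$$
c(B)\le Q\,(r(A)+\ve_2).
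$$
\end{lemma}

\begin{proof}
By~\eqref{rows} and Plancherel's theorem, the first hypothesis gives
$$
\int|g(x,\eta)|^2d\eta\le
Q\left(\int_{(S_x)^c}|f(x,y)|^2dy+\int_{B^c}|g(x,\eta)|^2d\eta\right)
$$
for almost all $x\notin A$. The second gives
$$
\int|g(x,\eta)|^2dx\le
Q\left(\int_{A^c}|g(x,\eta)|^2dx+
\int_{(\Sigma^\eta)^c}|\hat f(\xi,\eta)|^2d\xi\right)
$$
for almost all $\eta\notin B$. It remains to integrate these
inequalities over $A^c$ and $B^c$, respectively.
\end{proof}

Every application of Lemma~\ref{transfer} loses a constant factor, even
when the slices are very thin. The next lemma allows us to cross any
number of consecutive scales with thin slices at the price of a single
factor.

\begin{lemma}\label{thin}
Let $A_p\subset\dots\subset A_q$ and $B_p\subset\dots\subset B_q$.
Suppose that, for $p\le k<q$,
$$
|S_x||B_{k+1}|\le\frac18\quad\text{if }x\notin A_k,\qquad\quad
|A_{k+1}||\Sigma^\eta|\le\frac18\quad\text{if }\eta\notin B_k.
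$$
Then $m(A_p,B_p)\le2m(A_q,B_q)+4\ve$.
\end{lemma}

\begin{proof}
The set $(A_q\times B_q)\setminus(A_p\times B_p)$ is contained in
$G_1\cup G_2$, where
$$
G_1=\bigcup_{k=p}^{q-1}(A_{k+1}\setminus A_k)\times B_{k+1},\qquad
G_2=\bigcup_{k=p}^{q-1}A_{k+1}\times(B_{k+1}\setminus B_k).
$$
For almost all $x\in A_{k+1}\setminus A_k$, inequality~\eqref{e1} with
$u=f(x,\cdot)$, $E=S_x$ and $F=B_{k+1}$ shows that
$$
\int_{B_{k+1}}|g(x,\eta)|^2d\eta\le\frac14\int|g(x,\eta)|^2d\eta+
2\int_{(S_x)^c}|f(x,y)|^2dy.
$$
The sets $A_{k+1}\setminus A_k$ are disjoint and lie in $A_p^c$. We
integrate over them and sum to obtain
$\|g\|^2_{G_1}\le r(A_p)/4+2\ve_1$. In the same way, \eqref{e2} with
$u=g(\cdot,\eta)$, $E=A_{k+1}$ and $F=\Sigma^\eta$ gives
$\|g\|^2_{G_2}\le c(B_p)/4+2\ve_2$. By~\eqref{prod},
$$
m(A_p,B_p)-m(A_q,B_q)\le\frac12\,m(A_p,B_p)+2\ve,
$$
which is the required inequality.
\end{proof}

\section{Proof of the conjecture for $d=2$}

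\begin{theorem}\label{step}
Let $d=d_1+d_2$, and suppose that $L=\max\{L_{d_1},L_{d_2}\}$ is finite.
Then
$$
\cC(S,\Sigma)\le5\exp\{(16L+500)(|S||\Sigma|)^{1/2}\}
$$
for all sets $S,\Sigma\subset\oR^d$ of finite measure.
\end{theorem}

\begin{proof}
Put $D=(|S||\Sigma|)^{1/2}$. The case $D=0$ is covered by
Lemma~\ref{small}. If $D>0$, then~\eqref{inv}, applied to a dilation,
allows us to assume that $|S|=|\Sigma|=D$.

We apply Lemma~\ref{layers} to the function $x\to|S_x|$, obtaining sets
$A_k\subset\oR^{d_1}$ and numbers $s_k$. We also apply it to
$\eta\to|\Sigma^\eta|$, obtaining sets $B_k\subset\oR^{d_2}$ and numbers
$\sigma_k$. Let $\theta_k=2^{k+2}(s_k+\sigma_k)$. Then
\begin{equation}
|S_x||B_{k+1}|\le\theta_k\quad\text{if }x\notin A_k,\qquad\quad
|A_{k+1}||\Sigma^\eta|\le\theta_k\quad\text{if }\eta\notin B_k,
\label{theta}
\end{equation}
and Fubini's theorem gives
\begin{equation}
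\sum_{k\in\oZ}\theta_k\le8(|S|+|\Sigma|)=16D.
\label{sum}
\end{equation}
We call an index $k$ {\it heavy} if $\theta_k>1/8$ and {\it light}
otherwise. By~\eqref{sum}, the number $h$ of heavy indices is at most
$128D$.

Now take $f\in L^2(\oR^d)$ and put $m_k=m(A_k,B_k)$ in the notation of
Sect.~3. In view of~\eqref{theta} and the definition of $L$, we can use
Lemma~\ref{transfer} with $Q=4e^{L\theta_k}$. Together
with~\eqref{prod}, it gives
$$
m_k\le r(A_k)+c(B_k)\le4e^{L\theta_k}\bigl(c(B_{k+1})+r(A_{k+1})+\ve\bigr)
\le4e^{L\theta_k}(2m_{k+1}+\ve).
$$
Consequently,
\begin{equation}
m_k+\ve\le8e^{L\theta_k}(m_{k+1}+\ve)\qquad\text{for every }k.
\label{heavy}
\end{equation}
If all the indices $p,\dots,q-1$ are light, then Lemma~\ref{thin}
applies and
\begin{equation}
m_p+\ve\le5(m_q+\ve).
\label{light}
\end{equation}

The range $-n\le k<n$ consists of at most $h$ heavy indices and at most
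$h+1$ maximal runs of light indices. We use~\eqref{heavy} for each heavy
index and~\eqref{light} for each run. Taking~\eqref{sum} into account,
we find that
$$
m_{-n}+\ve\le5^{h+1}8^he^{16LD}(m_n+\ve)\le5e^{(16L+500)D}(m_n+\ve),
$$
since $128\ln40<500$. Let $n\to\infty$. The measure of
$A_{-n}\times B_{-n}$ tends to zero, so $m_{-n}\to\|g\|^2=\|f\|^2$. The
sets $A_n\times B_n$ increase to $\oR^d$, so $m_n\to0$. Hence
$\|f\|^2\le5e^{(16L+500)D}\ve$, and the proof is complete.
\end{proof}

Taking $d_1=d_2=1$, we obtain~\eqref{conj} in the plane.

\begin{corollary}\label{plane}
For all sets $S,\Sigma\subset\oR^2$ of finite measure,
$$
\cC(S,\Sigma)\le5\exp\{C_*(|S||\Sigma|)^{1/2}\},\qquad C_*=16L_1+500.
$$
\end{corollary}

By~\eqref{low}, this estimate is optimal apart from the values of the
two constants.

\begin{remark}
The same proof shows that $\cC(S,\Sigma)<\infty$ whenever the numbers
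$\theta_k$ are finite and only finitely many of them exceed $1/8$. This
covers some sets of infinite measure. It suffices that $t\varphi^*(t)$
tend to zero as $t\to0$ and as $t\to\infty$ for each of the functions
$\varphi(x)=|S_x|$ and $\varphi(\eta)=|\Sigma^\eta|$.
\end{remark}

\section{The use of Beckner's inequality}

Induction on $d$ in Theorem~\ref{step} gives~\eqref{root} with a
constant depending on $d$. To remove this dependence, we use the
Babenko-Beckner inequality~\cite{Be} with the exponents $4/3$ and $4$:
\begin{equation}
\|\hat u\|_{L^4(\oR^d)}\le\omega^{-d/4}\|u\|_{L^{4/3}(\oR^d)},\qquad
\omega=\frac{3\sqrt3}{4}>1.
\label{beck}
\end{equation}

\begin{theorem}\label{free}
There is an absolute constant $C$ such that~\eqref{root} holds for every
$d\ge2$ and all sets $S,\Sigma\subset\oR^d$ of finite measure.
\end{theorem}

\begin{proof}
By Theorem~\ref{step}, it is enough to show that the sequence $L_d$ is
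bounded. Let $d\ge2$, and assume that
$\Lambda=\max\{L_1,\dots,L_{d-1}\}$ is finite. Take $E,F\subset\oR^d$ of
finite measure and put $N=|E||F|$. From~\eqref{beck} and H\"older's
inequality we get $\rho(E,F)^4\le\omega^{-d}N$. If $N\le\omega^d/16$,
then $\cC(E,F)\le4$ by Lemma~\ref{small}. Otherwise
$$
\ln\frac54<\frac14<N^{1/2}\le4\omega^{-d/2}N,
$$
and Theorem~\ref{step} gives
$\cC(E,F)\le4\exp\{(16\Lambda+501)N^{1/2}\}$. The two cases together
show that
$$
L_d\le4\omega^{-d/2}(16\Lambda+501).
$$
In particular, every $L_d$ is finite. As soon as $\omega^{d/2}\ge128$,
the right-hand side is at most $\Lambda/2+16\le\max\{\Lambda,32\}$.
Hence the sequence is bounded.
\end{proof}

\section{The exponent $1/d$ in higher dimensions}

For $d\ge3$ the argument of Sect.~4 cannot go below the square root,
because the number of heavy indices may be of order
$(|S||\Sigma|)^{1/2}$. We now show that mild information about one of
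the sets allows a much shorter chain of carriers. We keep the splitting
and the notation of Sect.~3.

\begin{lemma}\label{chain}
Let $A_0,\dots,A_{J-1}\subset\oR^{d_1}$ and
$B_0,\dots,B_J\subset\oR^{d_2}$, where $J\ge1$, $B_0=\varnothing$ and
$\Sigma\subset\oR^{d_1}\times B_J$. Suppose that $Q\ge1$ and that, for
$0\le k<J$,
$$
\cC(A_k,\Sigma^\eta)\le Q\quad\text{if }\eta\notin B_k,\qquad\quad
\cC(S_x,B_{k+1})\le Q\quad\text{if }x\notin A_k.
$$
Then $\ln\cC(S,\Sigma)\le J(3+2\ln Q)$.
\end{lemma}

\begin{proof}
Lemma~\ref{transfer} gives
$$
c(B_k)+\ve\le2Q\,(r(A_k)+\ve)\le(2Q)^2(c(B_{k+1})+\ve).
$$
We have $c(B_0)=\|f\|^2$, and
$c(B_J)=\|\hat f\|^2_{\oR^{d_1}\times B_J^c}\le\ve$ by~\eqref{rows}.
Therefore $\|f\|^2\le2(2Q)^{2J}\ve$, and $(2J+1)\ln2\le3J$.
\end{proof}

\begin{theorem}\label{products}
Let $\Pi=F_1\times\dots\times F_l\subset\oR^d$, where each $F_j$ is a
subset of $\oR$ or $\oR^2$ of finite positive measure, and let
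$\gamma\ge0$ be an integer with $l\le2^\gamma$. Suppose that
$$
\Sigma\subset\Pi,\qquad|S||\Sigma|\le D^d,\qquad|S||\Pi|\le2^JD^d,
$$
where $D\ge1$ and $J\ge1$ is an integer. Then
$$
\ln\cC(S,\Sigma)\le K_\gamma J^\gamma D,\qquad
K_\gamma=4^\gamma(C_*+3)-1.
$$
\end{theorem}

\begin{proof}
We argue by induction on $\gamma$. If $l=1$, then $d\le2$, and
$\ln\cC(S,\Sigma)\le(C_*+2)D=K_0D$ by the definition of $L_1$ or by
Corollary~\ref{plane}. This includes the case $\gamma=0$. If $|S|=0$,
then Lemma~\ref{small} applies.

Let $l\ge2$ and $|S|>0$. We write
$\Pi=\Pi_1\times\Pi_2\subset\oR^{d_1}\times\oR^{d_2}$, where each
$\Pi_i$ has at least one and at most $2^{\gamma-1}$ factors. Put
$$
a_k=\frac{2^kD^{d_1}}{|\Pi_1|},\qquad b_k=\frac{2^kD^d}{|S||\Pi_1|},
$$
and define
$$
A_k=\{x\colon|S_x|>|S|/a_k\},\qquad
B_k=\{\eta\colon|\Sigma^\eta|>2^{-k}|\Pi_1|\}\qquad(0\le k<J)
$$
and $B_J=\Pi_2$. Since $\Sigma\subset\Pi$, we have
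$\Sigma^\eta\subset\Pi_1$, $B_0=\varnothing$ and $B_k\subset\Pi_2$.
Chebyshev's inequality gives $|A_k|\le a_k$ and
$|B_k|\le2^k|\Sigma|/|\Pi_1|\le b_k$ for $k<J$. The hypothesis on
$|S||\Pi|$ gives $|B_J|\le b_J$.

Let $0\le k<J$. If $\eta\notin B_k$, then
$$
|A_k||\Sigma^\eta|\le D^{d_1},\qquad|A_k||\Pi_1|\le2^JD^{d_1}.
$$
If $x\notin A_k$, then
$$
|S_x||B_{k+1}|\le\frac{|S|\,b_{k+1}}{a_k}=2D^{d_2},\qquad
|S_x||\Pi_2|\le\frac{|S|\,b_J}{a_k}\le2^JD^{d_2}.
$$
Thus the inductive hypothesis applies to the pairs $(A_k,\Sigma^\eta)$
and $(S_x,B_{k+1})$, with the same $J$ and with $2D$ in place of $D$.
Lemma~\ref{chain} with $\ln Q=2K_{\gamma-1}J^{\gamma-1}D$ now yields
$$
\ln\cC(S,\Sigma)\le(4K_{\gamma-1}+3)J^\gamma D=K_\gamma J^\gamma D,
$$
as claimed.
\end{proof}

\begin{definition}
Let $E\subset\oR^d$ have finite positive measure. We denote by
$\varkappa(E)\in[1,\infty]$ the infimum of $|\Pi|/|E|$ over all sets
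$\Pi\supset E$ which, in some linear coordinates, are products of
subsets of $\oR$ and $\oR^2$.
\end{definition}

\begin{corollary}\label{shape}
Let $d\ge2$ and $\gamma=\lceil\log_2d\rceil-1$. If $S,\Sigma\subset\oR^d$
have finite positive measure and
$\varkappa=\min\{\varkappa(S),\varkappa(\Sigma)\}$ is finite, then
$$
\cC(S,\Sigma)\le
4\exp\{C_d(1+\ln\varkappa)^{\gamma}(|S||\Sigma|)^{1/d}\}.
$$
\end{corollary}

\begin{proof}
By~\eqref{inv}, we may assume that $\Sigma\subset\Pi$, where $\Pi$ is a
product in the standard coordinates and $|\Pi|\le2\varkappa|\Sigma|$.
After permuting the coordinates and pairing off the linear factors, we
have $l=\lceil d/2\rceil\le2^\gamma$ factors. If $|S||\Sigma|\le1/4$, we
use Lemma~\ref{small}. Otherwise we use Theorem~\ref{products} with
$D=(4|S||\Sigma|)^{1/d}$ and $J=\lceil\log_2(2\varkappa)\rceil$.
\end{proof}

To compare this with~\eqref{jam}, let $\Sigma$ be open and let
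$w(\Sigma)$ be the mean, over all directions, of the measure of its
orthogonal projection onto a line. Averaging over rotations, we find an
orthonormal frame in which the measures of the $d$ coordinate
projections have sum at most $d\,w(\Sigma)$. Their product is then at
most $w(\Sigma)^d$, whence
$$
\varkappa(\Sigma)\le w(\Sigma)^d/|\Sigma|,\qquad\text{that is,}\qquad
\varkappa(\Sigma)^{1/d}(|S||\Sigma|)^{1/d}\le|S|^{1/d}w(\Sigma).
$$
So Corollary~\ref{shape} contains the mean width estimates and improves
their dependence on the shape from a power to a power of the logarithm.
It also applies to widely scattered sets. If $\Sigma$ is a union of $n$
translates of one parallelepiped, then the product of its projections
onto the directions of the edges shows that $\varkappa(\Sigma)\le n^d$.
The loss relative to~\eqref{conj} is then at most a factor
$(1+\ln n)^\gamma$ in the exponent.

Sets made up of thin pieces with different orientations may have a large
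value of $\varkappa$ even when the pieces are few. They can be treated by
another choice of the chain.

\begin{theorem}\label{convex}
Let $\Sigma\subset\oR^d$ be a union of at most $n$ compact convex sets,
and let $S$ have finite measure. If $|S||\Sigma|\le D^d$ and $D\ge1$,
then
$$
\ln\cC(S,\Sigma)\le C_d\,n^{2d-2}D.
$$
\end{theorem}

\begin{proof}
For $d=1$ this holds with $C_1=L_1+2$. Let $d\ge2$, assume the statement
in dimension $d-1$, and take $d_1=1$, $d_2=d-1$. Pieces of measure zero
may be discarded, and Lemma~\ref{small} applies if none remain. So let
$\Sigma=\Sigma_1\cup\dots\cup\Sigma_n$, where the $\Sigma_i$ are convex
bodies.

Let $P_i$ be the projection of $\Sigma_i$ onto $\oR^{d_2}$ and put
$b_i=|P_i|$. We number the bodies so that $b_1\le\dots\le b_n$. The
function $\eta\to|\Sigma_i^\eta|$ is concave and nonnegative on $P_i$.
The region under its graph has volume $|\Sigma_i|$ and contains the cone
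with base $P_i$ and vertex at any point of the graph. Hence
$|\Sigma_i^\eta|\le d|\Sigma|/b_i$ for all $\eta$. We set
$B_k=P_1\cup\dots\cup P_k$, so that $B_0=\varnothing$ and
$|B_k|\le nb_k$ for $k\ge1$. For $0\le k<n$ we set
$$
a_k=\frac{Db_{k+1}}{|\Sigma|},\qquad A_k=\{x\colon|S_x|>|S|/a_k\},
$$
so that $|A_k|\le a_k$. If $\eta\notin B_k$, then only the bodies with
$i>k$ contribute to $\Sigma^\eta$, and
$|A_k||\Sigma^\eta|\le ndD$. If $x\notin A_k$, then
$$
|S_x||B_{k+1}|\le n|S||\Sigma|/D\le(nD)^{d-1}.
$$
Each of the sets $\Sigma^\eta$ and $B_{k+1}$ is a union of at most $n$
compact convex sets. Therefore Lemma~\ref{chain} applies with $J=n$ and
$\ln Q=\max\{dC_1,C_{d-1}\}\,n^{2d-3}D$, and the theorem follows.
\end{proof}

\section{A decomposition theorem and a Hardy-type theorem}

In~\cite{S}, statements about common carriers are dual to decomposition
theorems. The dual form of Theorem~\ref{free} is as follows.

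\begin{theorem}
Let $d\ge2$ and let $S,\Sigma\subset\oR^d$ have finite measure. Every
$u\in L^2(\oR^d)$ can be written as $u=u_1+u_2$, where $u_1=0$ on $S$,
$\hat u_2=0$ on $\Sigma$, and
$$
\|u_1\|^2+\|u_2\|^2\le5\exp\{C(|S||\Sigma|)^{1/2}\}\,\|u\|^2
$$
with the absolute constant $C$ of Theorem~\ref{free}.
\end{theorem}

\begin{proof}
Let $P_1$ be the orthogonal projection onto the functions that vanish on
$S$, and $P_2$ the one onto the functions whose Fourier transforms vanish
on $\Sigma$. Inequality~\eqref{main} says that
$P_1+P_2\ge\cC(S,\Sigma)^{-1}I$. Put $v=(P_1+P_2)^{-1}u$ and
$u_i=P_iv$. Then
$\|u_1\|^2+\|u_2\|^2=\langle u,v\rangle\le\cC(S,\Sigma)\|u\|^2$.
\end{proof}

Let $\alpha,\beta>0$. A function of the Gelfand-Shilov class
$S^\beta_\alpha$ decreases like $\exp\{-a|x|^{1/\alpha}\}$, and its
Fourier transform decreases like $\exp\{-b|\xi|^{1/\beta}\}$. The class
is trivial exactly when $\alpha+\beta<1$ (see~\cite{GS}). In the plane
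the same threshold is obtained when only the areas of the level sets are
prescribed. The case $\alpha=\beta=1/2$ below is a version of Hardy's
theorem. In one variable, results of this kind are due to
Nazarov~\cite{N}.

\begin{theorem}
Let $f\in L^2(\oR^2)$, and suppose that for all large $t$
$$
|\{|f|>e^{-t}\}|\le at^{2\alpha},\qquad
|\{|\hat f|>e^{-t}\}|\le bt^{2\beta}.
$$
If $\alpha+\beta<1$, or if $\alpha+\beta=1$ and $ab\le C_*^{-2}$, then
$f=0$.
\end{theorem}

\begin{proof}
Denote these level sets by $S(t)$ and $\Sigma(t)$. We have
$$
\|f\|^2_{S(t)^c}\le\sum_{j\ge0}e^{-2(t+j)}a(t+j+1)^{2\alpha}=O(e^{-3t/2}),
$$
and likewise $\|\hat f\|^2_{\Sigma(t)^c}=O(e^{-3t/2})$. Under either
hypothesis, Corollary~\ref{plane} gives $\cC(S(t),\Sigma(t))\le5e^t$ for
large $t$. Hence $\|f\|^2=O(e^{-t/2})$ as $t\to\infty$.
\end{proof}

With~\eqref{jam} in place of Corollary~\ref{plane}, this argument stops
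at $\alpha+\beta=1/2$.

Finally, inequality~\eqref{main} is equivalent to an observability
estimate at two times for the free Schr\"odinger equation, as observed
in~\cite{WWZ}. If $u(t)=e^{it\Delta}u_0$ on $\oR^2$ and $T>0$, then
$|u(T,x)|=(4\pi T)^{-1}|\hat f(x/4\pi T)|$, where
$f(x)=e^{i|x|^2/4T}u_0(x)$. Corollary~\ref{plane} therefore gives
$$
\|u_0\|^2\le5\exp\left\{\frac{C_*(|S||\Sigma|)^{1/2}}{4\pi T}\right\}
\left(\|u_0\|^2_{S^c}+\|u(T)\|^2_{\Sigma^c}\right)
$$
for arbitrary planar sets of finite measure. The first term
of~\eqref{jam} leads to an exponent of order $T^{-2}$ as $T\to0$. The
order $T^{-1}$ obtained here is optimal by~\eqref{inv} and~\eqref{low}.

\begin{thebibliography}{99}

\bibitem{AB} W.~O.~Amrein and A.~M.~Berthier, On support properties of
$L^p$-functions and their Fourier transforms, {\it J. Funct. Anal.}
{\bf 24} (1977), 258--267.

\bibitem{Be} W.~Beckner, Inequalities in Fourier analysis, {\it Ann. of
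Math.} {\bf 102} (1975), 159--182.

\bibitem{B} M.~Benedicks, On Fourier transforms of functions supported
on sets of finite Lebesgue measure, {\it J. Math. Anal. Appl.} {\bf 106}
(1985), 180--183.

\bibitem{FM} N.~Fontes-Merz, A multidimensional version of Tur\'an's
lemma, {\it J. Approx. Theory} {\bf 140} (2006), 27--30.

\bibitem{GS} I.~M.~Gelfand and G.~E.~Shilov, {\it Generalized
Functions}, vol.~2, Academic Press, New York, 1968.

\bibitem{HJ} V.~Havin and B.~J\"oricke, {\it The Uncertainty Principle
in Harmonic Analysis}, Springer, Berlin, 1994.

\bibitem{J} Ph.~Jaming, Nazarov's uncertainty principles in higher
dimension, {\it J. Approx. Theory} {\bf 149} (2007), 30--41.

\bibitem{LL} E.~H.~Lieb and M.~Loss, {\it Analysis}, 2nd ed., Amer.
Math. Soc., Providence, RI, 2001.

\bibitem{M} R.~Meshulam, An uncertainty inequality for finite abelian
groups, {\it European J. Combin.} {\bf 27} (2006), 63--67.

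\bibitem{N} F.~L.~Nazarov, Local estimates for exponential polynomials
and their applications to inequalities of the uncertainty principle
type, {\it Algebra i Analiz} {\bf 5} (1993), no.~4, 3--66; English
transl., {\it St. Petersburg Math. J.} {\bf 5} (1994), 663--717.

\bibitem{SVW} C.~Shubin, R.~Vakilian and T.~Wolff, Some harmonic
analysis questions suggested by Anderson-Bernoulli models, {\it Geom.
Funct. Anal.} {\bf 8} (1998), 932--964.

\bibitem{S} M.~A.~Soloviev, Decomposition theorems and kernel theorems
for a class of functional spaces, {\it Izv. Math.} {\bf 70} (2006);
arXiv version of August 2007.

\bibitem{WWZ} G.~Wang, M.~Wang and Y.~Zhang, Observability and unique
continuation inequalities for the Schr\"odinger equation, {\it J. Eur.
Math. Soc.} {\bf 21} (2019), 3513--3572.

\end{thebibliography}

\end{document}
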